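\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\RR}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fj}{\mathfrak j}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{center}
\large\textbf{Spectral analysis on symmetric spaces of higher rank}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Let $X=G/K$ be a symmetric space of the noncompact type. When $X$ has rank one, the closed span of the translates of any smooth function $f\neq0$ contains a plane wave. Helgason presents this analog of a theorem of Schwartz in \cite[\S9]{He1} and leaves open whether it holds in higher rank.

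If $f$ may grow arbitrarily fast, a negative answer follows easily from Gurevich's Euclidean example \cite{G}. But bounded functions, matrix coefficients of Banach representations and automorphic forms all grow at most exponentially. We settle the question for functions of such growth. \emph{The theorem is true in rank two and false in every rank $\geq3$.} In rank $\geq 3$ it fails even for a bounded function, and it holds for $L^p$ functions exactly when $p\leq2$.

We deduce this from the corresponding results for $\RR^n$. Schwartz's theorem holds in the plane for all functions of exponential growth. For $n\geq3$ it holds for growth $\exp(|x|/\log^\alpha|x|)$ if and only if $\alpha>1$.

\medskip
\noindent\emph{Notation.} $\E$ and $\D$ are the spaces of smooth functions and of test functions. For $f$ in $\E(\RR^n)$ or $\E(X)$, $V_f$ is the closed span of its translates in that space. We put $\hat g(z)=\int g(x)e^{-ix\cdot z}dx$ and
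\[
\omega_\alpha(r)=r\,(\log(e+r))^{-\alpha}.
\]
On $X$ we use the notation of \cite{He1}: $o$ is the origin, $W$ the Weyl group of $\fa$, $\varphi_\lambda$ the spherical function, $\tilde k$ the spherical transform and $\times$ convolution. We write $|x|=d(o,x)$. The \emph{plane waves} are the functions $e_{\lambda,b}(x)=e^{(i\lambda+\rho)(A(x,b))}$, $\lambda\in\fa_c^*$, $b\in K/M$.

\section{Spectral analysis on $\RR^n$ and on $X$}

Schwartz \cite{Sc} proved that $V_f$ contains an exponential for each $f\neq0$ in $\E(\RR)$. By the Hahn--Banach theorem and regularization, in any dimension
\begin{equation}\label{HB}
e^{i\lambda\cdot x}\in V_f\iff \hat g(\lambda)=0\ \text{ for all } g\in\D(\RR^n)\text{ with } g*f=0 .
\end{equation}
So the question is whether a system of convolution equations with a nonzero solution has an exponential solution. For $n\geq2$ this is known for one equation \cite{M}, for rotation invariant systems \cite{BST} and for slowly decreasing systems \cite{BT}. Gurevich \cite{G} showed that it is false in general.

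One may instead restrict the solution. Let $\omega\geq0$ be increasing and subadditive with $\int_1^\infty\omega(r)r^{-2}dr<\infty$. By the theorem of Beurling and Domar \cite{D}, the Fourier transforms of the elements of a proper closed ideal of $L^1(e^{\omega(|x|)}dx)$ have a common real zero. Together with \eqref{HB} this gives
\begin{equation}\label{BD}
0\neq f=O(e^{\omega_\alpha(|x|)}),\ \alpha>1\quad\Longrightarrow\quad V_f\text{ contains an exponential}.
\end{equation}
In the plane much more is true.

\begin{theorem}\label{plane}
Let $f\in\E(\RR^2)$, $f\neq0$, and $|f(x)|\leq Ce^{a|x|}$ with $a\geq0$. For each $b>a$ the space $V_f$ contains an exponential $e^{i\lambda\cdot x}$ with $|\Im\lambda|\leq b$.
\end{theorem}

In higher dimensions the exponent in \eqref{BD} cannot be lowered.

\begin{theorem}\label{space}
Let $n\geq3$. There are $f\in\E(\RR^n)$ and finitely many $g_j\in\D(\RR^n)$ such that
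\[
f(0)\neq0,\qquad |f(x)|\leq Ce^{\omega_1(|x|)},\qquad g_j*f=0,
\]
and the $\hat g_j$ have no common zero in $\CC^n$. Thus $V_f$ contains no exponential.
\end{theorem}

On $X$, the rank one theorem is due to Bagchi and Sitaram \cite{BS} for $K$-invariant functions and to Helgason and Sitaram in general (see \cite[Theorem 9.1]{He1}). In higher rank, Berenstein and Gay \cite{BG} showed that spectral synthesis fails, and Narayanan and Sitaram \cite{NS} obtained positive results under additional radial symmetry. Our main result is the following.

\begin{theorem}\label{main}
\textup{(i)} Let $X$ have rank at most two. If $f\in\E(X)$, $f\neq0$, and $|f(x)|\leq Ce^{a|x|}$ for some $a$, then $V_f$ contains a plane wave.

\textup{(ii)} Let $X$ have rank at least three. There is a $K$-invariant $f\in\E(X)$, $f\neq0$, with
\[
|f(x)|\leq C\varphi_0(x)\,e^{\omega_1(|x|)},
\]
such that $V_f$ contains no plane wave. This $f$ lies in $L^p(X)$ for $2<p\leq\infty$.

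\textup{(iii)} Let $X$ have any rank and let $f\in\E(X)$, $f\neq0$. If $|f(x)|\leq C\varphi_0(x)e^{\omega_\alpha(|x|)}$ with $\alpha>1$, or if $f\in L^p(X)$ with $1\leq p\leq2$, then $V_f$ contains a plane wave.
\end{theorem}

Part (iii) is a transfer of \eqref{BD}, included to show that (ii) is sharp.

The change at dimension three has a geometric cause. A curve in $\CC^2$ defined by a function of exponential type has area $O(r^3)$ in the ball of radius $r$. In codimension two there is no such bound, as Cornalba and Shiffman \cite{CS} discovered. The area bound drives \S3, and its failure makes \S5 possible.

\section{Superharmonic functions on a curve in $\CC^2$}

Fix $b>2$ and put $T_b=\{z\in\CC^2:|\Im z|<b\}$. Let $F=(F_1,F_2,\dots)$ be a sequence of entire functions and $|F|=(\sum|F_j|^2)^{1/2}$. We assume
\begin{equation}\label{hyp}
\begin{gathered}
|F_j(z)|\leq2^{-j}e^{|\Im z|^2-b^2},\qquad |F|>0\text{ on }\overline{T_b},\\
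F_1\not\equiv0\text{ has exponential type}.
\end{gathered}
\end{equation}
Let $z:S\to\CC^2$ be the normalization of the curve $F_1=0$. This is a proper map. Let $S(p,r)$ and $S(r)$ be the inverse images of the open balls of radius $r$ about $z(p)$ and $0$. We give $S$ the induced metric; its isolated zeros do not affect the integral identities below. We have
\begin{equation}\label{geom}
\Delta|z-z_0|^2=4,\qquad \Delta|\Im z|^2=2,\qquad \operatorname{area}S(r)\leq Cr^3\quad(r\geq1),
\end{equation}
the last by Jensen's formula.

Put $\Omega=z^{-1}(T_b)$ and $u=1-\log|F\circ z|$. On $\overline\Omega$ the function $u$ is continuous and at least $1$. For each $M$, the function $\min(u,M)$ is locally Lipschitz and superharmonic on $S$. Let $v_M$ be the least superharmonic majorant of $(u-M)_+$ on $\Omega$. Then $0\leq v_M\leq u$, and $v_M$ decreases as $M$ increases.

We have no upper bound for $u$ at infinity. The next result takes the place of one.

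\begin{proposition}\label{curve}
As $M\to\infty$, $v_M\to0$ uniformly on compact subsets of $\Omega$.
\end{proposition}

\begin{proof}
By Poisson modification, $v_M$ is harmonic where $u<M$. It also tends to $0$ at $q\in\partial\Omega$ if $u<M$ on $\overline\Omega\cap S(q,1)$. Indeed, with $z^0=z(q)$, the harmonic function
\[
\beta=\Re\sum_j(z_j-z^0_j)^2+4(b^2-\Im z^0\cdot\Im z)
\]
vanishes at $q$ and is at least $|z-z^0|^2$ on $\Omega$. For large $C$, the function equal to $\min(u,C\beta)$ in $S(q,1)$ and to $u$ elsewhere is therefore a superharmonic majorant of $(u-M)_+$ on $\Omega$.

By Dini's theorem it suffices to prove pointwise convergence. Suppose that $v_M(p_0)\geq2\theta u(p_0)$ for all $M$, where $p_0\in\Omega$ and $\theta>0$. Let $R$ be large and choose $M$ with $u<M$ on $\overline\Omega\cap S(6R)$. Then $v=v_M$, extended by zero outside $\Omega$, is continuous and subharmonic on $S(5R)$. Put
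\[
\Lambda=\log R,\qquad L=44b\Lambda,\qquad m=\lfloor R/L\rfloor .
\]
The positive constants $c,C$ below do not depend on $R$, $M$ or the index $i$.

\medskip\noindent
\emph{(a) A chain of domains.} Put $\theta_i=2\theta-(i+1)\theta/R$, so that $\theta_i\geq\theta$ for $i\leq m$. Suppose that $p_i\in\Omega$ satisfies $v(p_i)\geq\theta_{i-1}u_i$, where $u_i=u(p_i)$. The function $s=v-\theta_iu$ is subharmonic on $\Omega\cap S(5R)$ and negative on $\partial\Omega\cap S(5R)$, and $s(p_i)\geq\theta u_i/R$. Let $D_i$ be the component containing $p_i$ of
\[
\{q\in\Omega\cap S(p_i,L):s(q)>s(p_i)/2\}.
\]
Its closure is compact in $\Omega$. By the maximum principle it reaches $\partial S(p_i,L)$. The harmonic function
\[
H=\Re\sum_j\cosh\frac{z_j-z_j(p_i)}{2b}
\]
is positive on $\Omega$, equals $2$ at $p_i$, and is at least $\frac14e^{L/4b}=\frac14R^{11}$ on $\Omega\cap\partial S(p_i,L)$. Comparing $s-s(p_i)/2$ with a multiple of $H$ on $D_i$, we get $\max_{\overline{D_i}}s\geq R^{10}s(p_i)$.

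Let $p_{i+1}$ be a point of $\overline{D_i}$ where $u$ is largest. Then $v(p_{i+1})\geq\theta_iu_{i+1}$, so the construction continues for $0\leq i\leq m$. All the points lie in $S(2R)$. Since $u\geq s$ on $\Omega$,
\begin{equation}\label{chain}
u_{i+1}\geq R^8u_i;\qquad R^{-2}u_i\leq u\leq u_{i+1}\ \text{ and }\ v\geq\theta u\ \text{ on }D_i .
\end{equation}

The function $U=\min(u,M)+25R^2$ is positive and superharmonic on $S(5R)$, and $v\leq U$. Put $\ell=\log U$. For $1\leq i\leq m$ define
\[
I_i=[\log u_i-2\Lambda,\ \log u_{i+1}+\Lambda],\qquad g_i=\exp\bigl(-\operatorname{dist}(\ell,I_i)/\Lambda\bigr).
\]
By \eqref{chain}, $U\leq2u$ and $g_i=1$ on $D_i$, and $\sum_ig_i\leq C$ everywhere. Hence, by \eqref{geom}, the numbers $N_i=R^{-2}\int_{S(4R)}g_i$ satisfy
\begin{equation}\label{total}
\sum_{i=1}^mN_i\leq CR .
\end{equation}
We shall prove that $N_i\geq cL\Lambda$. Then the sum is at least $cR\log R$, which contradicts \eqref{total} for large $R$. Fix $i$ and write $g=g_i$, $d=|z-z(p_i)|$.

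\medskip\noindent
\emph{(b) An upper bound for the energy.} Let $\eta\geq0$ be Lipschitz with compact support in $S(5R)$. Since $U$ is superharmonic, $\int\nabla U\cdot\nabla(\eta^2g/U)\geq0$. Also $|\nabla g|\leq\Lambda^{-1}g|\nabla\ell|$. Therefore
\[
\int\eta^2g|\nabla\ell|^2\leq2\int\eta g|\nabla\eta||\nabla\ell|+\Lambda^{-1}\int\eta^2g|\nabla\ell|^2 ,
\]
and we obtain a weighted form of the logarithmic Caccioppoli inequality,
\begin{equation}\label{cacc}
\int\eta^2g|\nabla\ell|^2\leq16\int g|\nabla\eta|^2 .
\end{equation}

Let $n(r)=r^{-2}\int_{d<r}g$. Integrating $g\,\Delta d^2=4g$ over $\{d<r\}$ and using $|\nabla d|\leq1$ gives the usual monotonicity inequality
\[
n'(r)\geq-r^{-2}\int_{d<r}|\nabla g|
\]
in the sense of distributions. For $r\leq R$, \eqref{cacc} gives $\int_{d<r}g|\nabla\ell|^2\leq64\,n(2r)$. So by the Cauchy--Schwarz inequality
\[
n'(r)\geq-\frac{8}{\Lambda r}\,n^*(r),\qquad\text{where } n^*(r)=\sup_{r\leq t\leq2R}n(t).
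\]
Since $n^*(R)\leq N_i$, it follows that $n^*(r)\leq N_i+8\Lambda^{-1}\int_r^Rn^*(t)\,dt/t$. Gronwall's lemma now gives $n^*(1)\leq e^8N_i$.

In \eqref{cacc} take $\eta$ equal to $1$ for $d\leq\sqrt R$, equal to $0$ for $d\geq R$, and linear in $\log d$ in between. There are $O(\Lambda)$ dyadic shells, and each contributes at most $CN_i\Lambda^{-2}$ to the right side. Thus
\begin{equation}\label{upper}
\int_{d<\sqrt R}g|\nabla\ell|^2\leq CN_i/\Lambda .
\end{equation}

\medskip\noindent
\emph{(c) A lower bound for the energy.} Now put
\[
\eta=\bigl(e^{-d/L}-e^{-\sqrt R/L}\bigr)_+,\qquad k=\eta g^{1/2}/U,\qquad w=vk .
\]
The function $w$ is in $H^1$ and has compact support in $\overline\Omega$. Integrating $w^2\Delta|\Im z|^2=2w^2$ by parts, we get
\begin{equation}\label{poinc}
\|w\|_2\leq2b\,\|\nabla w\|_2 .
\end{equation}
As $v$ is nonnegative and subharmonic, $\int\nabla v\cdot\nabla(vk^2)\leq0$, that is, $\int|\nabla w|^2\leq\int v^2|\nabla k|^2$. Using $v\leq U$, $|\nabla\eta|\leq L^{-1}(\eta+e^{-\sqrt R/L})$ and \eqref{geom}, we find
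\[
\int|\nabla w|^2\leq C\int_{d<\sqrt R}g|\nabla\ell|^2+CL^{-2}\int w^2+CR^3e^{-2\sqrt R/L}.
\]
For large $R$ the middle term is absorbed by \eqref{poinc} and the last term is small. So \eqref{upper} and \eqref{poinc} give
\begin{equation}\label{BV}
\int|\nabla(w^2)|\leq4b\int|\nabla w|^2\leq CN_i/\Lambda+1 .
\end{equation}

On the other hand $w\geq c$ on $D_i$. Let $Q=\sum_j(z_j-z_j(p_i))^2$. On $\overline\Omega$ we have $d^2\leq\Re Q+8b^2$. Hence $\Re Q$ takes every value $t\in(0,L^2/2)$ on $D_i$, and $\{\Re Q=t\}\cap\overline\Omega$ is a compact subset of $S(p_i,L)$. Let $t$ be a regular value. Then $\Im Q$ is strictly monotone along each component of $\{\Re Q=t\}$, so no component is compact. A component which meets $D_i$ must therefore reach $\partial\Omega$, where $w=0$. Consequently
\[
\int_{\{\Re Q=t\}\cap\Omega}|\nabla(w^2)|\,ds\geq c .
\]
Since $|\nabla\Re Q|\leq2L$ on $S(p_i,L)$, the coarea formula gives $\int|\nabla(w^2)|\geq cL$. With \eqref{BV} this proves $N_i\geq cL\Lambda$ for large $R$.
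\end{proof}

\section{Spectral analysis in the plane}

We keep the assumptions \eqref{hyp} and pass from the curve to the tube $T=T_{b-2}$.

\begin{lemma}\label{ext}
For each $r>0$ there is a plurisubharmonic function $\psi\leq0$ on $T$ such that, almost everywhere,
\begin{align}
\psi(z)&\geq-C(1+|z|)^2&&(|z|\leq r),\label{low}\\
\psi(z)&\leq\log|F(z)|+C_r(1+|z|)&&(z\in T).\label{up}
\end{align}
The constant $C$ does not depend on $r$.
\end{lemma}

\begin{proof}
By Proposition~\ref{curve} we can fix $M$ so that $v=v_M\leq1$ on the part of $S(r+2)$ lying over $\overline{T_{b-1}}$. We regard $v$ as a function on the regular part of the curve.

Let $e\in\CC^2$ be a unit vector which is not parallel to a line contained in the curve. This excludes only countably many complex directions. For $z\in T$ let $\zeta_j$ be the zeros of $\zeta\mapsto F_1(z+\zeta e)$ in the unit disk, repeated according to multiplicity, and let $n_e(z)$ be their number. Put $v_j=v(z+\zeta_je)$ and
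\[
\psi_e(z)=\log|F_1(z)|+\sum_j\bigl(-\log|\zeta_j|-2v_j\bigr)_+ .
\]
Locally in $z$, apply the Weierstrass factorization on a disk slightly larger than the unit disk. It writes $\psi_e$ as a pluriharmonic function plus the sum of $\max(\log|\zeta_j|,-2v_j)$ over the zeros in the larger disk. Off a proper analytic set the $\zeta_j$ are locally holomorphic and $z+\zeta_je$ is a regular point of the curve. So $\psi_e$ is plurisubharmonic off that set. Being locally bounded above, it extends plurisubharmonically to $T$.

Let $m_e(z)\leq0$ be the mean of $\log|F_1(z+\zeta e)|$ over $|\zeta|=1$. Jensen's formula gives
\begin{equation}\label{jensen}
\psi_e=m_e-\sum_j\min(-\log|\zeta_j|,\,2v_j).
\end{equation}
Thus $\log|F_1|\leq\psi_e\leq0$, and $\psi_e\geq m_e-2n_e$ for $|z|\leq r$.

Call $j$ \emph{active} if $|\zeta_j|<e^{-2v_j}$, and put $\kappa=e^{-M}/2$. Since $v\geq u-M$, we have $|F(z+\zeta_je)|\geq2\kappa e^{-v_j}$. By Cauchy's estimate $|F|$ has Lipschitz constant at most $1$ on $T_{b-1}$. There are two cases.

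If some active $j$ has $|\zeta_j|\leq\kappa e^{-v_j}$, then $|F(z)|\geq\kappa e^{-v_j}$, while $\psi_e(z)\leq-2v_j$ by \eqref{jensen}. Otherwise every active $j$ has $\kappa e^{-v_j}<|\zeta_j|<e^{-2v_j}$. Then $|\zeta_j|>\kappa^2$, and each term of the sum defining $\psi_e$ is at most $2\log(1/\kappa)$. In both cases
\[
\psi_e\leq\log|F|+2(1+n_e)\log(1/\kappa).
\]

Let $\psi$ be the average of $\psi_e$ over the unit sphere. The mean $\mu(z,t)$ of $\log|F_1|$ over the sphere of radius $t$ about $z$ is increasing and convex in $\log t$. It is $O(1+|z|)$ at $t=2(1+|z|)$ and at $t=4(1+|z|)$. This follows from the exponential type of $F_1$ and from Poisson's inequality at a fixed point of the unit ball where $F_1\neq0$. So its slope in $\log t$ is $O(1+|z|)$ for $t\leq 2(1+|z|)$. The average of $n_e$ is this slope at $t=1$, and the average of $m_e$ is $\mu(z,1)\geq-C(1+|z|)^2$. This proves \eqref{low} and \eqref{up}.
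\end{proof}

We use two standard results, valid because $T$ is pseudoconvex.

\smallskip\noindent
\emph{H\"ormander's theorem} \cite[Theorem 4.4.2]{Ho}. If $\Phi$ is plurisubharmonic and $\alpha$ is a $\bar\partial$-closed $(0,1)$-form, there is a solution of $\bar\partial s=\alpha$ with
\[
\int|s|^2e^{-\Phi}(1+|z|^2)^{-2}\leq\int|\alpha|^2e^{-\Phi},
\]
provided the right side is finite.

\smallskip\noindent
\emph{Skoda's theorem} \cite[Th\'eor\`eme 1]{Sk}, for a sequence of generators in dimension two. If $h$ is holomorphic and $\int|h|^2|F|^{-10}<\infty$, then $h=\sum F_jh_j$ with $h_j$ holomorphic and $\int\sum|h_j|^2|F|^{-8}<\infty$.

\begin{proof}[Proof of Theorem~\ref{plane}]
After a dilation we may assume $b>a+2$. Suppose that $V_f$ contains no exponential with $\lambda\in\overline{T_b}$. By \eqref{HB} there is a sequence $g_j\in\D(\RR^2)$, $g_1\neq0$, with $g_j*f=0$, whose transforms $F_j=\hat g_j$ have no common zero in $\overline{T_b}$. Multiplying the $g_j$ by small constants, we obtain \eqref{hyp}.

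Let $\mathcal H$ be the space of holomorphic $L^2$ functions on $T$ and let $J$ be the closure of $\sum F_j\mathcal H$. For $\varepsilon>0$ put
\[
E(z)=\exp\bigl(-\varepsilon\cosh(z_1/b)-\varepsilon\cosh(z_2/b)\bigr).
\]
On $T$ we have $|E|\leq\exp(-ce^{c|z|})$ for some $c>0$. We claim that $E\in J$.

Let $\chi$ be a cutoff function equal to $1$ for $|z|\leq r-1$ and to $0$ for $|z|\geq r$, with $|\nabla\chi|\leq2$. Take $\psi$ from Lemma~\ref{ext} and solve $\bar\partial s=E\bar\partial\chi$ with the weight $\Phi=10\psi+\log|E|$. By \eqref{low},
\[
\int_T\frac{|s|^2e^{-10\psi}}{|E|\,(1+|z|^2)^{2}}
\leq C\int_{T\cap\{|z|\geq r-1\}}|E|\,e^{10C(1+|z|)^2}.
\]
The right side tends to $0$ as $r\to\infty$. Since $\psi\leq0$, the holomorphic function $h=\chi E-s$ tends to $E$ in $\mathcal H$. For each fixed $r$, \eqref{up} and the decay of $E$ give $\int|h|^2|F|^{-10}<\infty$. By Skoda's theorem $h=\sum F_jh_j$, and the series converges in $\mathcal H$ because $|F_j|\leq2^{-j}$ on $T$. So $h\in J$, and the claim follows.

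The space $J$ is stable under multiplication by bounded holomorphic functions. Hence $E\hat g\in J$ for every $g\in\D(\RR^2)$. Letting $\varepsilon\to0$, we get $\hat g\in J$.

By Plancherel's theorem each element of $\mathcal H$ has the form $\hat k$ with
\[
\int|k(x)|e^{a|x|}dx\leq C\|\hat k\|_{\mathcal H},
\]
because $a<b-2$. So $\hat k\mapsto(k*f)(0)$ is continuous on $\mathcal H$. It vanishes on each $F_j\mathcal H$ and hence on $J$. Therefore $(g*f)(0)=0$ for all $g\in\D(\RR^2)$. Thus $f=0$, a contradiction.
\end{proof}

\section{Moving a multiple zero in $\CC^3$}

The function in Theorem~\ref{space} will be a limit of exponential polynomials. Each has a single real frequency, of high multiplicity, and these frequencies tend to infinity. In this section we move the frequency by one step.

Let $p\in\RR^3$. We call an ideal $\fj\subset\CC[z_1,z_2,z_3]$ \emph{curvilinear at $p$ over the first axis} if $\fj=(\xi^d,\eta,\zeta)$ for some $d\geq1$, where
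\[
\xi=z_1-p_1,\qquad\eta=z_2-\alpha(z_1),\qquad\zeta=z_3-\beta(z_1).
\]
Here $\alpha,\beta$ are real polynomials with $\alpha(p_1)=p_2$ and $\beta(p_1)=p_3$. Interchanging $z_1$ and $z_2$ gives the notion over the second axis.

A \emph{solution} of $\fj$ is a function $f(x)=\Theta(e^{ix\cdot z})$, where $\Theta$ is a linear combination of derivatives at $z=p$ which vanishes on $\fj$. Write $z(\xi,\eta,\zeta)$ for the point with coordinates $\xi,\eta,\zeta$. Then
\begin{equation}\label{sol}
f(x)=\frac1{2\pi i}\oint e^{ix\cdot z(\xi,0,0)}\,Q(1/\xi)\,\frac{d\xi}{\xi},
\end{equation}
where $Q$ is a polynomial of degree less than $d$ and the contour is any circle about $0$.

We use the norm $\|f\|=\sup|f(x)|e^{-C_0\omega_1(|x|)}$, where $C_0$ is an absolute constant fixed in the next proof.

\begin{lemma}\label{move}
Let $\fj$ be curvilinear at $p$ over the first axis, let $f$ be a solution of $\fj$, and let $P_1,\dots,P_4\in\fj$. Let $\frac12\leq\nu-p_2\leq\frac32$ and $\delta>0$. Then there exist:

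\textup{(i)} an ideal $\fj'$, curvilinear over the second axis at a point $p'\in\RR^3$ with $p_2'=\nu$ and $|p_1'-p_1|<\delta$;

\textup{(ii)} polynomials $q_i$ with $\xi P_i+q_i\in\fj'$ and $|q_i(z)|\leq\delta e^{\sqrt{|z|}}$ on $\CC^3$;

\textup{(iii)} a solution $f'$ of $\fj'$ with $\|f'-f\|<\delta$.
\end{lemma}

\begin{proof}
Let $N$ be a large integer, $m=4^N$ and $r=1-2^{-N-1}$. Constants $C$ may depend on the data but not on $N$. For $c\in[\frac14,2]$ put
\[
w(\eta)=\frac1r\Bigl(1-\Bigl(\frac{\eta+c}{2c}\Bigr)^N\Bigr),\qquad w_0=w(0),\qquad t=w_0^{\,m^2/d}.
\]
The polynomial $w$ has a simple zero at $c$. The numbers $w_0$ and $t$ do not depend on $c$, and $1-2^{-N}\leq w_0\leq1-2^{-N-1}$. Hence
\begin{equation}\label{tsize}
\tfrac12\,8^N\leq d\log(1/t)\leq2\cdot8^N .
\end{equation}
In particular $\exp(CN^2m)=t^{-o(1)}$ as $N\to\infty$.

\medskip\noindent
(i) Let $\gamma(\eta)$ be the curve
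\begin{equation}\label{gamma}
\xi=t/\eta,\qquad\zeta=\bigl(w(\eta)^m-w_0^m\bigr)/N .
\end{equation}
The point $p'=\gamma(c)$ is real, with $p_1'=p_1+t/c$ and $p_2'=c+\alpha(p_1+t/c)$. For large $N$ we can choose $c$ so that $p_2'=\nu$.

Let $\fj'$ consist of the polynomials $P$ for which $P\circ\gamma$ vanishes at $c$ to order at least $m^2$. The curve has real coefficients, and $dz_2/d\eta=1+O(t)$ at $c$. Near $p'$ it is therefore a graph over the second axis. Replacing the two functions defining this graph by their Taylor polynomials, we see that $\fj'$ is curvilinear.

\medskip\noindent
(ii) Modulo $\fj'$ we have
\begin{equation}\label{rel1}
\xi\eta\equiv t,\qquad \xi\zeta\equiv t\,\frac{w^m-w_0^m}{N\eta},
\end{equation}
and the last quotient is a polynomial in $\eta$. So is $\sigma=(1-w/w_0)/\eta$. On the curve,
\[
\xi^{d+1}=t^{d+1}\sigma^{d+1}(1-w/w_0)^{-d-1}.
\]
Expand this in powers of $w$, omit the powers from $m^2$ on, and use $w^m=N\zeta+w_0^m$. This gives
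\begin{equation}\label{rel2}
\xi^{d+1}\equiv t\,\sigma^{d+1}\sum_{0\leq j,k<m}\binom{j+mk+d}{d}\,\frac{t^d}{w_0^{\,j+mk}}\;w^j\,(N\zeta+w_0^m)^k .
\end{equation}
The third variable has reduced the degree from about $Nm^2$ to about $Nm$.

Since $t^d=w_0^{m^2}$, the fractions in \eqref{rel2} are at most $1$. Write $P_i$ as a combination of $\xi^d,\eta,\zeta$ with fixed polynomial coefficients. Then \eqref{rel1} and \eqref{rel2} give $\xi P_i\equiv-q_i$, where
\[
|q_i(z)|\leq t\,e^{CNm}(1+|z|)^{CNm}\leq t\,e^{CN^2m}e^{\sqrt{|z|}} .
\]
By \eqref{tsize} this proves (ii) for large $N$.

\medskip\noindent
(iii) Let $D$ be the image of the unit disk under $s\mapsto2c(1-rs)^{1/N}-c$, with the principal root. Then $w$ maps $D$ conformally onto the unit disk. The boundary $\partial D$ has length at most $C2^N$, and $|\Im\eta|\leq4\pi/N$ on it. The domain $D$ contains the disk $|\eta|\leq c/(8N)$, since there $|(1+\eta/c)^N-1|<\frac14$. Consider the form
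\[
\Xi=e^{ix\cdot\gamma(\eta)}\,Q(\eta/t)\Bigl(\frac{w_0}{w(\eta)}\Bigr)^{m^2}\frac{d\eta}{\eta}.
\]
Its only singularities in $\overline D$ are $0$ and $c$. The function $f'(x)=-\operatorname{Res}_{c}\Xi$ is a solution of $\fj'$, and
\begin{equation}\label{res}
f'-f=(\operatorname{Res}_0\Xi-f)-\frac1{2\pi i}\int_{\partial D}\Xi .
\end{equation}

On $\partial D$ we have $|Q(\eta/t)|\leq Ct^{1-d}$ and $|w_0/w|^{m^2}=t^d$. Also $|\xi|\leq CNt$ and $|\zeta|\leq2/N$ there. So $|\Im\gamma|\leq20/N$ for large $N$, and the integral in \eqref{res} is at most $t^{1/2}e^{20|x|/N}$ in modulus.

We compute $\operatorname{Res}_0\Xi$ on the circle $|\eta|=tN^2$, which is the circle $|\xi|=N^{-2}$. There $\eta$, $\zeta$ and $(w_0/w)^{m^2}-1$ are all $O(te^{CN})$, and $|\gamma-p|=O(N^{-2})$. Comparing with \eqref{sol} on the same circle and using \eqref{res}, we get
\[
|f'(x)-f(x)|\leq2t^{1/2}(1+|x|)\,e^{20|x|/N}.
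\]
If $|x|\leq2^{5N}$, then $\log(e+|x|)\leq4N$ and so $20|x|/N\leq80\,\omega_1(|x|)$. We take $C_0=80$. By \eqref{tsize} the required estimate then holds in this range.

If $|x|\geq2^{5N}$, we compute $f'$ on the circle $|\eta-c|=1/|x|$. There $|\Im\gamma|\leq C/|x|$ and $|w|\geq1/|x|$. Since $m^2=2^{4N}\leq|x|^{4/5}$,
\[
|f'(x)|\leq Ct^{-d}|x|^{m^2}\leq\exp(C|x|^{4/5}\log|x|).
\]
The function $f$ has polynomial growth. So in this range both $f$ and $f'$, divided by $e^{C_0\omega_1(|x|)}$, tend to $0$ uniformly as $N\to\infty$.
\end{proof}

\section{The case of $\RR^n$, $n\geq3$}

\begin{proof}[Proof of Theorem~\ref{space}]
We first work in three variables. For $k\geq0$ put $\nu_k=\lfloor k/2\rfloor+1$, and put $\nu_{-1}=0$. Let $i(k)=1$ for $k$ even and $i(k)=2$ for $k$ odd. Define
\[
\pi_k=1-z_{i(k)}^2/\nu_k^2,\qquad\Pi_k=\prod_{l\geq k}\pi_l .
\]
The entire function $\Pi_k$ is $\sin\pi z_1\sin\pi z_2$ divided by a polynomial. So $|\Pi_k|\leq C_ke^{2\pi|\Im z|}$, and $\Pi_k$ has no zero in $|z|<\nu_k$.

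We construct by induction the following objects.
\begin{itemize}
\item An ideal $\fj_k$, curvilinear over the axis $i(k)$ at a real point $p^k$. The coordinate of $p^k$ on that axis is $\nu_k$, and its coordinate on the axis $i(k+1)$ is within $\frac12$ of $\nu_{k-1}$.
\item A solution $f_k$ of $\fj_k$.
\item A quadruple $P^k$ of polynomials in $\fj_k$ whose only common zero is $p^k$.
\end{itemize}
We start with the maximal ideal at $p^0=(1,0,0)$, with $f_0=e^{ix_1}$ and with $P^0=(z_1-1,z_2,z_3,0)$.

Given stage $k$ and $\delta_k>0$, apply Lemma~\ref{move} to the polynomials $(\pi_k/\xi)P^k$ with $\nu=\nu_{k+1}$, interchanging the first two axes if $k$ is odd. This gives $\fj_{k+1}$, $f_{k+1}$ and a quadruple $P^{k+1}$ in $\fj_{k+1}$ with
\begin{equation}\label{step}
P^{k+1}=\pi_kP^k+q^k,\qquad|q^k|\leq\delta_ke^{\sqrt{|z|}},\qquad\|f_{k+1}-f_k\|\leq\delta_k .
\end{equation}

We can arrange that $p^{k+1}$ is the only zero of $P^{k+1}$. Let $\Gamma$ be the triple of generators of $\fj_{k+1}$ and let $B$ range over the complex $4\times3$ matrices. The pairs $(z,B)$ with $z\neq p^{k+1}$ and $P^{k+1}(z)+B\Gamma(z)=0$ form a complex manifold of dimension $11$. So for almost every $B$ there is no such $z$. We replace $P^{k+1}$ by $P^{k+1}+B\Gamma$ for a small such $B$. Then \eqref{step} still holds, provided the lemma was used with $\delta=\delta_k/4$.

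Choose $\delta_k\leq2^{-k-2}$ so small that $C_{k+1}\delta_k\leq2^{-k}$ and, for every $j\leq k$,
\[
\max_{|z|\leq\nu_j-1}|\Pi_{k+1}q^k|\leq2^{-k-2}\min_{|z|\leq\nu_j-1}|\Pi_jP^j| .
\]
The minima are positive, and $\Pi_{k+1}P^{k+1}-\Pi_kP^k=\Pi_{k+1}q^k$. Hence $\Pi_kP^k$ converges to a quadruple $F$ of entire functions \emph{without common zeros}. The convergence is uniform after division by $e^{\sqrt{|z|}+2\pi|\Im z|}$. Also $f_k$ converges in norm to a continuous function $f$ with $|f(0)|\geq\frac12$.

Now regard all these as functions of $n$ variables. The classical product
\[
s(\tau)=\prod_{k\geq1}\frac{\sin(k^{-4/3}\tau)}{k^{-4/3}\tau}
\]
has only real zeros and satisfies $|s(\tau)|\leq C\exp(-c|\tau|^{3/4}+C|\Im\tau|)$. The $n+1$ functions
\[
s_l(z)=\prod_{j=1}^ns(z_j+il),\qquad0\leq l\leq n,
\]
have no common zero, because each coordinate can make at most one of them vanish. By the Paley--Wiener theorem $s_lF_j=\hat g_{lj}$ with $g_{lj}\in\D(\RR^n)$. These $4(n+1)$ transforms have no common zero.

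Similarly $s_l\Pi_kP^k_j$ is the transform of a test function $g^k_{lj}$. These functions have supports in a fixed ball and tend uniformly to $g_{lj}$. Since $P_j^k\in\fj_k$, we have $g^k_{lj}*f_k=0$. In the limit, $g_{lj}*f=0$.

Finally, a dilation replaces $C_0$ by $1$ in the bound for $f$. Convolution with a narrow test function of integral one makes $f$ smooth and keeps $f(0)\neq0$.
\end{proof}

\section{The Abel transform}

We now transfer these results to $X$ by the method of \cite{BS}. Subscripts $K$ and $W$ denote invariant functions. We need the following facts (\cite[\S\S7 and 9]{He1}, \cite[Ch.~IV]{He2}, \cite[Chs.~III and IV]{He3}).

\smallskip
(a) The Abel transform $\A:\D_K(X)\to\D_W(\fa)$ is bijective, and $(\A k)\sphat=\tilde k$. If $\A k$ is supported in the ball of radius $r$ about the origin, then so is $k$.

\smallskip
(b) Its transpose $\A^*$ maps $\E_W(\fa)$ continuously onto $\E_K(X)$, and
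\[
(\A^*u)(gK)=\int_Ku(H(gk))\,e^{-\rho(H(gk))}\,dk,\qquad|H(gk)|\leq|gK| .
\]
It takes the $W$-average of $e^{i\lambda}$ to $\varphi_\lambda$. Moreover $\A^*(u*\A k)=\A^*u\times k=k\times\A^*u$.

\smallskip
(c) If a closed $G$-invariant subspace of $\E(X)$ contains $\varphi_\lambda$, then it contains $e_{s\lambda,b}$ for some $s\in W$. This part of the argument in \cite[\S9]{He1} holds in every rank. One chooses $s$ so that $-s\lambda$ is simple. The subspace then contains the Poisson transforms with parameter $s\lambda$ of all functions in $L^2(K/M)$, and $e_{s\lambda,b}$ is a limit of these.

\smallskip
(d) For $H$ in the closed positive chamber, $\varphi_0(\exp H\cdot o)\leq C(1+|H|)^Ce^{-\rho(H)}$ and $\rho(H)\geq c|H|$. The polar volume density is at most $Ce^{2\rho(H)}$.

\smallskip
Let $B_r=\{x\in X:|x|\leq r\}$. The next lemma uses supports and the Plancherel formula in the manner of Anker \cite{A}.

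\begin{lemma}\label{transfer}
Let $f\in\E(X)$, $f\neq0$. There is a nonzero $u\in\E(\fa)$ with
\[
|u(H)|\leq C\|f\|_{L^2(B_{|H|+C})}
\]
such that $V_f$ contains a plane wave whenever $V_u$ contains an exponential.
\end{lemma}

\begin{proof}
Averaging a suitable translate of $f$ over $K$, we get a nonzero $K$-invariant $f_0\in V_f$ with $\|f_0\|_{L^2(B_r)}\leq\|f\|_{L^2(B_{r+C})}$. Write $f_0=\A^*u_0$. Choose $\kappa\in\D_W(\fa)$ so that $u=u_0*\kappa\neq0$.

Let $k_H\in\D_K(X)$ be such that $\A k_H$ is the $W$-average of $\kappa(H-\cdot)$. Then $u(H)=\int_Xf_0k_H$. By (a), $k_H$ is supported in $B_{|H|+C}$, and $|\tilde k_H(\lambda)|\leq|\hat\kappa(-\lambda)|$ for real $\lambda$. By the Plancherel formula $\|k_H\|_2$ is bounded independently of $H$. This gives the estimate.

If $e^{i\lambda}\in V_u$, then $e^{i\lambda}$ is a limit of functions $u_0*g$ with $g\in\D(\fa)$. Average over $W$ and apply $\A^*$. By (b), $\varphi_\lambda$ is a limit of functions $k\times f_0$, and these lie in $V_f$. Now use (c).
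\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(i) The function $u$ of Lemma~\ref{transfer} has at most exponential growth. Apply Theorem~\ref{plane}, or Schwartz's theorem if the rank is one.

\smallskip
(iii) By (d), $\|\varphi_0\|_{L^2(B_r)}$ grows at most polynomially. Under the first hypothesis we therefore have $u=O(e^{\omega_{\alpha'}(|H|)})$ for $1<\alpha'<\alpha$, and \eqref{BD} applies. Under the second, left convolution with a suitable element of $\D(G)$ replaces $f$ by a nonzero element of $V_f$ in $L^p\cap L^\infty\subset L^2$. Then $u$ is bounded, and \eqref{BD} applies again.

\smallskip
(ii) Let $u$ and $g_j$ be the functions on $\fa$ given by Theorem~\ref{space}. For each complex vector $c=(c_j)$ consider
\[
\Psi_c(\lambda)=\prod_{s\in W}\sum_jc_j\hat g_j(s\lambda).
\]
This is the Fourier transform of an element of $\D_W(\fa)$ which annihilates all the $W$-transforms of $u$ under convolution. For each $\lambda$, no factor vanishes identically in $c$, so $\Psi_c(\lambda)\neq0$ for some $c$. The $\Psi_c$ span a finite-dimensional space. By (a) it has a basis $\tilde k_1,\dots,\tilde k_N$ with $k_j\in\D_K(X)$. The $\tilde k_j$ have no common zero.

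Let $f$ be the image under $\A^*$ of the $W$-average of $u$. By (b),
\begin{equation}\label{final}
f(o)=u(0)\neq0,\qquad|f(x)|\leq C\varphi_0(x)e^{\omega_1(|x|)},\qquad f\times k_j=0 .
\end{equation}
By (d), $f\in L^p(X)$ for $2<p\leq\infty$. The equations $h\times k_j=0$ hold for every $h\in V_f$, whereas $e_{\lambda,b}\times k_j=\tilde k_j(\lambda)e_{\lambda,b}$. So $V_f$ contains no plane wave.
\end{proof}

\begin{remark}
The same argument shows that $V_f$ in (ii) contains no nonzero joint eigenfunction of the invariant differential operators. Applied to Gurevich's example in $\RR^2$, it shows that the growth assumption in (i) cannot be omitted in rank two. We have not determined whether Theorem~\ref{plane} extends to some growth faster than exponential.
\end{remark}

\section{Tauberian theorems and the Pompeiu problem}

The dual form of Theorem~\ref{main} is a Tauberian theorem for compactly supported functions. It needs neither a lower bound on the transforms nor the radial symmetry assumed in \cite{NS}.

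\begin{corollary}
Let $1\leq p<2$. The following are equivalent.

\textup{(i)} $X$ has rank at most two.

\textup{(ii)} If the spherical transforms of a family in $\D_K(X)$ have no common zero in $\fa_c^*$, then the $G$-translates of the family span a dense subspace of $L^p(X)$.
\end{corollary}

\begin{proof}
Put $k^\vee(g)=k(g^{-1})$; its spherical transform is $\tilde k(-\lambda)$. A function $f\in L^{p'}(X)$ annihilates the translates of $k^\vee$ exactly when $f\times k=0$. So \eqref{final} disproves (ii) in rank at least three, already for a finite family.

Let the rank be at most two, and suppose that some $f\neq0$ in $L^{p'}(X)$ satisfies $f\times k=0$ for all $k$ in a family. After a left convolution we may take $f$ smooth and bounded. By Theorem~\ref{main}(i), $V_f$ contains some $e_{\lambda,b}$. Then $\lambda$ is a common zero of the $\tilde k$.
\end{proof}

In the same way, the criterion of Brown, Schreiber and Taylor \cite{BST} for the Pompeiu property carries over to rank two for functions of exponential growth.

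\begin{corollary}
Let $X$ have rank two and let $\mathcal K$ be a family of compact subsets of $X$. Suppose that a nonzero continuous function of at most exponential growth has integral zero over $gE$ for all $g\in G$ and $E\in\mathcal K$. Then some plane wave has the same property.
\end{corollary}

\begin{proof}
The smooth functions with this property form a closed $G$-invariant subspace of $\E(X)$. After a left convolution the given function lies in this subspace and is still nonzero and of exponential growth. Apply Theorem~\ref{main}(i).
\end{proof}

\end{document}
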